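# Random Delaunay complexes on manifolds: the critical dimensions are four and eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension $d\ge3$, the Delaunay complex of a dense sample of a manifold need not triangulate it. We determine what happens for random samples. On a closed Riemannian $d$-manifold of nonconstant curvature, the Delaunay complex of a Poisson sample of intensity $n$ is homeomorphic to the manifold with probability $\exp(-\Theta(n^{1-4/d}))$. It is homotopy equivalent to the manifold with probability $\exp(-\Theta(n^{1-8/d}))$. The same holds for the restricted Delaunay complex of every closed hypersurface other than a round sphere. We also show that all sufficiently fine generic nets give the correct homotopy type if and only if the curvature is constant.

## 1. Introduction

Let $M$ be a closed connected $C^\infty$ manifold of dimension $d\ge3$, with a distance $D$ of one of two kinds:

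* **(R)** $D$ is the geodesic distance of a smooth Riemannian metric.
* **(E)** $M$ is a submanifold of a Euclidean space and $D(x,y)=|x-y|$. Gradients, geodesics and volumes then refer to the induced Riemannian metric.

For finite $P\subset M$ and nonempty $\sigma\subset P$, the Voronoi face of $\sigma$ is
$$V_P(\sigma)=\{x\in M: D(x,p)=D(x,P)\text{ for all }p\in\sigma\}.$$
The *Delaunay complex* is the abstract simplicial complex $\operatorname{Del}(P)=\{\sigma:V_P(\sigma)\ne\emptyset\}$. In case (E) it is called the restricted Delaunay complex. The set $P$ is *$\varepsilon$-dense* if $D(x,P)<\varepsilon$ for all $x$. It is an *$\varepsilon$-net* if, in addition, its points are at least $\varepsilon$ apart.

### Previous results

On surfaces, every sufficiently dense generic sample gives a triangulation. See [16, 12] for (R), and [1] for surfaces in $\mathbb R^3$, where the best sampling constants are due to Shewchuk [19] and Khoury [15]. Random samples therefore give a model of random triangulated surfaces, used for example in [9].

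Corresponding claims in higher dimensions [17] turned out to be false. Building on Cheng, Dey and Ramos [11], Oudot [18] constructed hypersurfaces in $\mathbb R^4$ with arbitrarily fine, well-separated samples whose restricted Delaunay complexes have the wrong homeomorphism type, and even the wrong homotopy type. His hypersurface is adapted to the sample. Boissonnat, Dyer, Ghosh and Martynchuk [8] gave, for each $d\ge3$, one Riemannian manifold with arbitrarily fine generic nets whose Delaunay complexes are not homeomorphic to it. They expected such failures to be widespread.

The known positive results for general manifolds assign weights to the points [11] or move them into specially chosen positions [7]. For random samples there are results on Voronoi percolation [5], on mean characteristics of a Voronoi cell [10], and on Čech complexes [6]. These leave a basic question open:

> Does the Delaunay complex of a random sample recover $M$ with high probability?

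To my knowledge, the answer was not known for general manifolds in any dimension $d\ge3$, either up to homeomorphism or up to homotopy.

### New results

For orthonormal $e,u\in T_oM$, put
$$J_o(e,u)=-\tfrac16\sec(e,u)\ \text{ in case (R)},\qquad J_o(e,u)=-\tfrac14\langle \mathrm{II}(e,e),\mathrm{II}(u,u)\rangle\ \text{ in case (E)},$$
where $\mathrm{II}$ is the second fundamental form. Call $(M,D)$ *exceptional* if $J_o(e,u)$ is independent of $u$ for every $o$ and $e$. Since $J_o$ is symmetric and any two vectors have a common perpendicular, each $J_o$ is then constant.

In case (R), exceptional means **constant sectional curvature**, by Schur's lemma. A hypersurface is exceptional exactly when it is a **round sphere**. Indeed, if $\mathrm{II}_o\neq0$, the condition makes $\mathrm{II}_o$ scalar on $e^\perp$ for a dense set of $e$, so every point is umbilic.

Let $\mu$ be a probability measure on $M$ whose density is bounded above and bounded away from zero. Let $P_n$ be a Poisson process of intensity $n\mu$, and set
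$$\pi_1(n)=\mathbb P[\operatorname{Del}(P_n)\text{ is homeomorphic to }M],$$
$$\pi_2(n)=\mathbb P[\operatorname{Del}(P_n)\text{ is homotopy equivalent to }M].$$
Positive constants $c,C$ depend only on $(M,D,\mu)$ and may change from line to line.

**Theorem 1.** *For $k=1,2$ and all large $n$:*

*(a) $\pi_k(n)\ge\exp(-Cn^{1-4k/d})$.*

*(b) If $(M,D)$ is not exceptional, then $\pi_k(n)\le\exp(-cn^{1-4k/d})$.*

*For $n$ independent points of law $\mu$, (b) holds unchanged, and (a) holds in the form $\pi_k(n)\ge1-Cn^{1-4k/d}$.*

For Poisson samples of any non-exceptional manifold, this gives the following behaviour as $n\to\infty$.

| Dimension | Probability of homeomorphism | Probability of homotopy equivalence |
|---|---|---|
| $3$ | tends to $1$ | tends to $1$ |
| $4$ | bounded away from $0$ and $1$ | tends to $1$ |
| $5,6,7$ | tends to $0$ | tends to $1$ |
| $8$ | tends to $0$ | bounded away from $0$ and $1$ |
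| $\ge9$ | tends to $0$ | tends to $0$ |

The second theorem turns the examples of [18, 8] into a classification. "Generic" is a full-measure condition defined in Section 2.

**Theorem 2.** *If $(M,D)$ is not exceptional, then for arbitrarily small $\varepsilon$ there is a generic $\varepsilon$-net $P$ with $\dim H_d(\operatorname{Del}(P);\mathbb F_2)\ge2$. This inequality persists under small perturbations of $P$. In case (R) the following are equivalent:*

1. *$M$ has constant sectional curvature.*
2. *For all small $\varepsilon$, the Delaunay complex of every generic $\varepsilon$-net is homeomorphic to $M$.*
3. *For all small $\varepsilon$, the Delaunay complex of every generic $\varepsilon$-net is homotopy equivalent to $M$.*

*For hypersurfaces in case (E), the same holds with condition 1 replaced by "$M$ is a round sphere".*

We do not identify limits in the two critical dimensions. For exceptional submanifolds of codimension at least two we prove only Theorem 1(a).

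### The idea

Oudot's key observation is that the Voronoi face dual to a *sliver*, a simplex with nearly cocircular vertices, is so unstable that a tiny bump in the manifold changes the complex. Four nearly cocircular points destroy the homeomorphism type, and a fifth destroys the homotopy type.

We keep the manifold fixed and let its curvature supply the bump. At scale $\varepsilon=n^{-1/d}$, curvature is a relative perturbation of size $\varepsilon^2$. The $(d-2)$-sphere through $d$ points has codimension two, so placing another point that close to it costs a factor $\varepsilon^4$ in probability. The analogues of Oudot's two configurations therefore occur about $n\varepsilon^4$ and $n\varepsilon^8$ times (Section 6).

Sections 3–5 prove that no more likely mechanism exists. The main step is that a wrong homotopy type forces a second sliver, which is present after a distinguished vertex of the first has been deleted. We use the closed ball criterion of Edelsbrunner and Shah [13], and adapt the Euclidean comparison of Delaunay and Čech radius functions due to Bauer and Edelsbrunner [3]. Bounding the volume of the positions that complete a sliver is an idea from mesh generation; see [7].

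## 2. Critical triples and slivers

### Charts

Put $H(x,p)=D(x,p)^2/2$ and $h_p=H(\cdot,p)$. Write $B(x,r)$ for the open $D$-ball.

In case (R), let $\varphi_o=\exp_o$. In case (E), let $\varphi_o$ be the local inverse of the orthogonal projection of $M$ to $T_oM$, with $\varphi_o(0)=o$. We identify $T_oM$ with $\mathbb R^d$ by an orthonormal frame. The standard Taylor expansions are
$$H(\varphi_ox,\varphi_op)=\tfrac12|x-p|^2+Q_o(x,p)+O((|x|+|p|)^5),$$
where $Q_o=-\frac16\langle \mathrm{Rm}(x,p)p,x\rangle$ in case (R), and $Q_o=\frac18|\mathrm{II}(x,x)-\mathrm{II}(p,p)|^2$ in case (E). Hence
$$H_{o,\varepsilon}(x,p):=\varepsilon^{-2}H(\varphi_o(\varepsilon x),\varphi_o(\varepsilon p))=\tfrac12|x-p|^2+\varepsilon^2E(o,\varepsilon,x,p),\tag{1}$$
where $E$ is smooth, including at $\varepsilon=0$, and $E(o,0,\cdot,\cdot)=Q_o$. For bounded $x,p$, its derivatives are bounded uniformly in $o$ and the frame. For orthonormal $e,u$,
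$$Q_o(te,u)=Q_o(te,0)+Q_o(0,u)+t^2J_o(e,u).\tag{2}$$
For nearby points we also have
$$\nabla h_p(x)=-\varphi_x^{-1}(p),\qquad |v|\le D(o,\varphi_ov)\le(1+C|v|^2)|v|,$$
and $D(o,\varphi_ov)$ has positive radial derivative at small $v\ne0$.

Fix $r_0>0$ so small that these facts hold on balls of radius $100r_0$. We also require balls of radius at most $r_0$ to be strongly geodesically convex. This is possible because the Hessian of $h_p$ is positive definite near $p$.

### Slivers

A *critical triple* $(x,\tau,\lambda)$ consists of a point $x$, a finite set $\tau$ of points at a common distance $r<r_0$ from $x$, and real numbers $(\lambda_p)_{p\in\tau}$ with
$$\sum_p\lambda_p=1,\qquad\sum_p\lambda_p\nabla h_p(x)=0.$$
Its *radius* is $r$ and its *level* is $t=r^2/2$. Put $\tau^+=\{p:\lambda_p>0\}$ and $\|\lambda\|=\sum|\lambda_p|$. The triple is *$P$-empty* if $\tau\subset P$ and $B(x,r)\cap P=\emptyset$.

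We call the triple a *sliver* if $r^2\|\lambda\|\ge a$, where $a>0$ is the constant in the next lemma.

**Lemma 3.** *For a suitable $a>0$, every critical triple that is not a sliver has the following properties.*

*(i) The function $L=\sum\lambda_ph_p$ has positive definite Hessian at $x$, and $L(y)>t$ whenever $0<D(x,y)\le2r$.*

*(ii) If the triple is $P$-empty and $\tau^+\subset\sigma\subset\tau$, then $x$ is the only point of $V_P(\sigma)$ at which $h_P:=\min_{p\in P}h_p$ is at most $t$.*

*Proof.* In the chart $\varphi_x$, on the closed Euclidean ball of radius $2r$, each $h_p$ has Hessian $I+O(r^2)$ by (1). So $L$ has Hessian $I+O(r^2\|\lambda\|)$, which is positive definite if $a$ is small. Since $L(x)=t$ and $\nabla L(x)=0$, (i) follows.

Let $y\in V_P(\sigma)$. Then $h_p(y)=h_P(y)$ when $\lambda_p>0$, and $h_p(y)\ge h_P(y)$ otherwise. Thus $L(y)\le h_P(y)$. If $h_P(y)\le t$, then $D(x,y)\le2r$, and (i) gives $y=x$. ∎

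Decrease $r_0$ so that $2r_0^2\le a$. Every sliver then has $\|\lambda\|\ge2$. In particular, a triple with nonnegative coefficients is never a sliver.

A *pivot* of a triple is a point $b\in\tau$ minimizing $\lambda_b$. The negative coefficients sum to $-(\|\lambda\|-1)/2$. So a sliver with $|\tau|\le d+1$ satisfies
$$\lambda_b\le-\|\lambda\|/(4d).\tag{3}$$

### Genericity

Call $P$ *generic* if the following hold.

* **(G1)** Whenever the points of $\tau\subset P$ are at a common distance less than $r_0$ from $x$, the vectors $\nabla h_p(x)$, $p\in\tau$, are affinely independent. In particular, $|\tau|\le d+1$.
* **(G2)** Distinct critical triples with vertices in $P$ and positive radius have distinct levels.

Subsets of generic sets are generic. By (G2), every critical triple with vertices in $P$ has nonzero coefficients and includes all points of $P$ on its sphere. Otherwise we could remove or add a point with coefficient zero.

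**Lemma 4.** *For every $m$, almost every $P\in M^m$ is generic.*

*Proof.* The map $(x,p_0,\dots,p_j)\mapsto(h_{p_i}(x)-h_{p_0}(x))_{i=1}^j$ is a submersion where $0<D(x,p_i)<r_0$. Parametric transversality gives (G1).

For (G2), first consider triples of positive radius with $j+1$ vertices and nonzero coefficients. Write $p_i=\varphi_x(v_i)$. In the variables $(x,v,\lambda,t)$, with $\sum\lambda_i=1$, these triples are defined by
$$H(x,\varphi_xv_i)-t=0\quad(0\le i\le j),\qquad\sum\lambda_iv_i=0.$$
These equations have independent differentials. To see this, take a linear relation with coefficients $a_i\in\mathbb R$ and $w\in\mathbb R^d$. Varying $\lambda$ shows that $\langle w,v_i\rangle$ is independent of $i$, and hence zero. Varying $v_i$ radially gives $a_i=0$. Varying $v_i$ freely then gives $w=0$.

So these triples form a manifold of dimension $d(j+1)$. Apply Sard's theorem to its projection to $M^{j+1}$. For almost every $\tau$, each such triple lies on one of a fixed countable family of smooth local sections of the projection. Along a section, differentiate $H(x,p)=t$ and sum with weights $\lambda_p$. This gives
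$$\nabla_p\,t=-\lambda_p\varphi_p^{-1}(x)\ne0\qquad(p\in\tau).$$

Suppose that two sections give distinct triples $(x,\tau,\lambda)$ and $(x',\tau',\lambda')$ with $t=t'$, at a configuration satisfying (G1). We claim that $t-t'$ has nonzero differential there. This is clear if $\tau\ne\tau'$.

If $\tau=\tau'$, then $x\ne x'$ by (G1). A vanishing differential would make $\varphi_p^{-1}(x)$ and $\varphi_p^{-1}(x')$ parallel for $p\in\tau$. They would point in opposite directions, since $D(p,x)=D(p,x')$. Thus $p$ would be the centre of a critical triple on $\{x,x'\}$ with positive coefficients. Its function $L$ equals $t$ at every point of $\tau$. As $|\tau|\ge2$, this contradicts Lemma 3(i).

Coincidences of levels therefore form a null set. Finally, almost every $\tau$ determines only countably many of these spheres, so for almost every $P$ no further point lies on one. This excludes zero coefficients. ∎

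### Voronoi faces

Let $P$ be generic and let $x\in V_P(\sigma)$ satisfy $D(x,P)<r_0$. Let $\tau\supset\sigma$ be the set of points of $P$ nearest to $x$, and fix $p_0\in\sigma$. By (G1), the functions
$$s_q=h_q-h_{p_0}\qquad(q\in\tau\setminus\{p_0\})$$
are part of a coordinate system at $x$. Locally, $V_P(\sigma)$ is given by $s_q=0$ for $q\in\sigma$ and $s_q\ge0$ for $q\in\tau\setminus\sigma$. It is thus a manifold with corners of dimension $d+1-|\sigma|$, on which $h_P=h_{p_0}$.

Call $x$ *stationary* if $dh_{p_0}\ge0$ on the tangent cone of the face at $x$. Every local minimum is stationary. At a stationary point, $dh_{p_0}=-\sum_{q\ne p_0}\lambda_q\,ds_q$ with $\lambda_q\le0$ for $q\notin\sigma$. Defining $\lambda_{p_0}$ by $\sum\lambda_q=1$, we obtain:

> **(S)** A stationary point of $V_P(\sigma)$ is the centre of a $P$-empty critical triple with $\tau^+\subset\sigma\subset\tau$.

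## 3. Without slivers, the complex is a triangulation

**Proposition 5.** *If $P$ is generic and $r_0$-dense, and there is no $P$-empty sliver, then $\operatorname{Del}(P)$ is homeomorphic to $M$.*

*Proof.* We first show that each nonempty face $V=V_P(\sigma)$ is a closed ball. By (S) and Lemma 3(ii), the function $h=h_P$ has exactly one stationary point $x$ on $V$, its global minimum. Put $t=h(x)$. If $\dim V=0$, every point is stationary, so $V=\{x\}$. Assume $\dim V>0$.

Use coordinates $(s,z)$ on $V$ centred at $x$, where $s=(s_q)_{q\in\tau\setminus\sigma}\ge0$. At $x$ we have $\partial h/\partial s_q=-\lambda_q>0$. On $\{s=0\}$ we have $h=L$, so $h(0,\cdot)$ has a nondegenerate minimum. Write
$$h(s,z)=h(0,z)+\sum s_qa_q(s,z),\qquad a_q>0.$$
Replace $s_q$ by $s_qa_q$ and apply the Morse lemma in $z$. In the new coordinates,
$$h=t+\sum s_q+|z|^2.$$

For small $\eta$, the set $W=V\cap\{h\le t+2\eta\}$ is therefore a convex body in this chart. Choose an interior point $x^\circ$ with $h(x^\circ)<t+\eta$. On $W$, the vector field $y\mapsto x^\circ-y$ points strictly into $V$ along every boundary face of $V$. By convexity, it strictly decreases $h$ where $h\ge t+\eta$.

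Near each nonstationary point there is also a strictly inward field that strictly decreases $h$. A partition of unity gives a strictly inward field $X$ on $V$ that equals $x^\circ-y$ on $\{h\le t+\eta\}$ and has $dh(X)<0$ on $\{h\ge t+\eta\}$.

All forward trajectories lie in the interior at positive times and converge uniformly to $x^\circ$. Let $S$ be a small coordinate sphere about $x^\circ$. Each nonconstant maximal trajectory crosses $S$ exactly once. Followed backwards from $\xi\in S$, it reaches $\partial V$ at a finite time $T(\xi)>0$ and then leaves $V$ immediately. Strict inwardness makes $T$ continuous. So $V$ is the ball bounded by $S$ with the collar $\{(\xi,u):0\le u\le T(\xi)\}$ attached. Hence $V$ is a closed ball.

The interiors of the faces partition $M$, and $\partial V_P(\sigma)=\bigcup_{\sigma'\supsetneq\sigma}V_P(\sigma')$. The faces thus form a regular CW decomposition of $M$ whose face poset is opposite to that of $\operatorname{Del}(P)$. A regular CW complex is homeomorphic to the order complex of its face poset [4]. Here that order complex is the barycentric subdivision of $\operatorname{Del}(P)$. ∎

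## 4. Without double slivers, the homotopy type is correct

A *double sliver* of $P$ consists of

* a $P$-empty sliver $(x,\tau,\lambda)$ of radius $r$, with a pivot $b$, and
* a $(P\setminus\{b\})$-empty sliver $(x',\tau',\lambda')$ of radius at most $r$, with $\tau\cap\tau'\ne\emptyset$.

Note that $b\notin\tau'$.

Let $\check C(P)$ be the nerve of the balls $B(p,r_0)$, $p\in P$. If $P$ is $r_0$-dense, these convex balls form a good cover of $M$. By the nerve theorem [14, §4G], the map $M\to\check C(P)$ given by any subordinate partition of unity is a homotopy equivalence.

**Proposition 6.** *If $P$ is generic and $r_0$-dense and has no double sliver, then the inclusion $\operatorname{Del}(P)\subset\check C(P)$ is a homotopy equivalence.*

*Proof.* Filter $K=\operatorname{Del}(P)$ and $\check C=\check C(P)$ by
$$\rho(\sigma)=\min_{V_P(\sigma)}h_P,\qquad\check\rho(\sigma)=\min_{y\in M}\max_{p\in\sigma}h_p(y).$$
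Both functions are monotone under inclusion and take finitely many values, all below $r_0^2/2$. On $K$ we have $\check\rho\le\rho$. We show by induction over these values that $K_{\le t}\subset\check C_{\le t}$ is a homotopy equivalence. At $t=0$, both complexes are the vertex set $P$.

We use an elementary fact. Suppose the simplices entering at one level can be partitioned into pairs $\{\sigma,\sigma\cup\{b\}\}$ for a fixed vertex $b$. Then removing these pairs in order of decreasing dimension is a sequence of elementary collapses.

Let $t>0$ be a value of $\rho$ or $\check\rho$. A minimizer defining $\rho(\sigma)$ gives a critical triple by (S). At a minimizer defining $\check\rho(\sigma)$, zero lies in the convex hull of the gradients of the functions attaining the maximum. This gives a critical triple with nonnegative coefficients. By (G2), there is exactly one critical triple $(x,\tau,\lambda)$ at level $t$ with $\tau\subset P$. Let $I$ be the set of points of $P$ strictly inside its sphere.

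*The Čech step.* If some coefficient is negative, no simplex enters $\check C$. Otherwise, the entering simplices are exactly those with $\tau\subset\sigma\subset\tau\cup I$. This condition is necessary by the previous paragraph, and sufficient by Lemma 3(i). If $I\ne\emptyset$, pairing along a vertex of $I$ collapses $\check C_{\le t}$ to $\check C_{<t}$. If $I=\emptyset$, only $\tau$ enters.

*The Delaunay step.* If $I\ne\emptyset$, no simplex enters $K$. Suppose $I=\emptyset$. By (S), each entering simplex satisfies $\tau^+\subset\sigma\subset\tau$. Every simplex in this interval has $\rho\le t$. If $\tau^+=\tau$, then exactly $\tau$ enters, by Lemma 3(ii). Otherwise choose a pivot $b$, so that $\lambda_b<0$.

**Claim.** *If $\tau^+\subset\sigma\subset\tau\setminus\{b\}$ and $\rho(\sigma)<t$, then $\rho(\sigma\cup\{b\})<t$.*

By Lemma 3(ii), the hypothesis forces $(x,\tau,\lambda)$ to be a sliver. Put $P'=P\setminus\{b\}$, fix $p_0\in\sigma$, and let
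$$Y=\{y\in V_{P'}(\sigma):h_{p_0}(y)<t\}.$$

The set $Y$ is connected. Otherwise, split it into two nonempty parts that are both open and closed in $Y$. By compactness of sublevel sets, $h_{p_0}$ attains a minimum on each part. Both minimizers are local minima on $V_{P'}(\sigma)$. By (S), they are centres of $P'$-empty triples of level below $t$ whose vertex sets contain $\sigma$. By Lemma 3(ii), the triple of larger or equal level is a sliver. This is a double sliver, contrary to the hypothesis.

The function $s_b=h_b-h_{p_0}$ is nonnegative somewhere on $Y$, because $\rho(\sigma)<t$. It is also negative somewhere on $Y$. Indeed, by (G1) there is a smooth curve $x(u)$ with $x(0)=x$ along which $s_b=-u$ and $s_q=0$ for all other $q\in\tau\setminus\{p_0\}$. Criticality gives
$$\frac{d}{du}\Big|_{u=0}h_{p_0}(x(u))=\lambda_b<0,$$
so $x(u)\in Y$ for small $u>0$.

By connectedness, $s_b$ vanishes at some $y\in Y$. Then $y\in V_P(\sigma\cup\{b\})$ and $h_P(y)<t$. This proves the claim.

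The converse of the claim holds by monotonicity. So the entering simplices are paired along $b$, and $K_{\le t}$ collapses to $K_{<t}$.

*Conclusion.* If $I=\emptyset$ and $\tau^+=\tau$, both complexes gain the same single simplex. The inclusion then remains a homotopy equivalence by the gluing lemma. In all other cases, each complex is unchanged or collapses to its predecessor. ∎

## 5. Slivers are rare: proof of Theorem 1(a)

For $s\le r_0$ and $\eta\subset M$ with $1\le|\eta|\le d$, let $T_s(\eta)$ be the set of points $b\notin\eta$ such that $\eta\cup\{b\}$ is the vertex set of a sliver with pivot $b$ and radius at most $s$.

**Lemma 7.** *Uniformly in $\eta$, we have $\operatorname{vol}T_s(\eta)\le Cs^{d+4}$.*

*Proof.* Fix $o\in\eta$ and work in the rescaled chart $v\mapsto\varphi_o(sv)$. The centre $x$ and all vertices have norm at most $2$, and $o=0$. By (1), criticality and equidistance give
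$$\sum\lambda_pp=x+O(s^2\|\lambda\|),\qquad |p|^2=2\langle x,p\rangle+O(s^2).$$
Since $s^2\|\lambda\|\ge a$, we also have $x=O(s^2\|\lambda\|)$. The lifted points $\hat p=(p,|p|^2)\in\mathbb R^{d+1}$ therefore satisfy
$$\sum\lambda_p\hat p=O(s^2\|\lambda\|).$$
Divide by $\lambda_b$ and use (3). It follows that $\hat b$ lies within $Cs^2$ of $W=\operatorname{span}\{\hat p:p\in\eta\}$.

Since $\hat o=0$, we have $\dim W\le d-1$. So $W^\perp$ contains orthonormal vectors of the form $(v,0)$ and $(w,\alpha)$, depending only on $\eta$. Write $b=\xi v+z$ with $z\perp v$. Then
$$|\xi|\le Cs^2,\qquad\big|\langle w,z\rangle+\alpha|z|^2+\alpha\xi^2\big|\le Cs^2.$$
For fixed $\xi$, we show that the admissible $z$ with $|z|\le2$ have $(d-1)$-volume $O(s^2)$.

If $|\alpha|\le1/10$, the expression inside the second absolute value has derivative at least $1/2$ in the direction $w/|w|$. This gives the bound.

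If $|\alpha|>1/10$, complete the square. Then $|z+w/(2\alpha)|^2$ is confined to a subinterval of $[0,49]$ of length $O(s^2)$. The bound follows because $u\mapsto u^{(d-1)/2}$ is Lipschitz on $[0,49]$ for $d\ge3$.

The rescaled volume is thus $O(s^4)$. Scaling back proves the lemma. ∎

Call a $P$-empty sliver a *$1$-obstruction*, and a double sliver a *$2$-obstruction*. The radius of an obstruction is the radius of its first sliver.

**Lemma 8.** *Let $U\subset M$ be open and $k\in\{1,2\}$. The probability that $P_n$ is generic and has a $k$-obstruction with all vertices in $U$ is at most $Cn^{1-4k/d}\operatorname{vol}U$. The same holds for $n$ independent points, for large $n$.*

*Proof.* Fix $s=2^{-j}r_0$ and consider obstructions with radius in $(s/2,s]$. Such an obstruction has $m\le2d+2$ distinct vertices. There are boundedly many ways to specify which labels belong to $\tau$ and $\tau'$ and which are the pivots $b$ and $b'$. Fix one of them, and fix a vertex $o$ other than these pivots. The following conditions are necessary.

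1. All vertices lie within $4s$ of $o\in U$.
2. We have $b\in T_s(\tau\setminus\{b\})$. If $k=2$, we also have $b'\in T_s(\tau'\setminus\{b'\})$.
3. Some ball of radius $s/2$ centred within $5s$ of $o$ contains no sample point.

The ball in condition 3 contains one of boundedly many balls of radius $s/4$ that depend only on $o$ and $s$. For fixed vertices, condition 3 thus has probability at most $Ce^{-cns^d}$.

To bound the volume of the tuples satisfying conditions 1 and 2, first integrate over $b$ with all other vertices fixed. Lemma 7 gives a factor $Cs^{d+4}$. If $k=2$, integrate next over $b'$. Its condition does not involve $b$, because $b\notin\tau'$, so we gain a second such factor.

By the Mecke formula, the expected number of tuples satisfying the three conditions is at most
$$Cn\operatorname{vol}(U)\,(ns^d)^{m-1}s^{4k}e^{-cns^d}=Cn^{1-4k/d}\operatorname{vol}(U)\,(ns^d)^{m-1+4k/d}e^{-cns^d}.$$
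The sum of $(ns^d)^{m-1+4k/d}e^{-cns^d}$ over dyadic $s$ is bounded independently of $n$.

For independent points, sum instead over at most $n^m$ tuples of indices, and bound the probability of condition 3 by $C(1-cs^d)^{n-m}$. ∎

**Proof of Theorem 1(a).** The sample is almost surely generic. By Propositions 5 and 6, it suffices to bound from below the probability that it is $r_0$-dense and has no $k$-obstruction. Density fails with probability at most $Ce^{-cn}$. Lemma 8 with $U=M$ therefore gives $\pi_k\ge1-Cn^{1-4k/d}$ in both models.

For the exponential bound in the Poisson model, put $R=n^{-1/d}\log n$. Take an $R$-net $z_1,\dots,z_N$, so that $N\le CR^{-d}$. Let $A_i$ be the event that either

* $B(z_i,R)$ contains no sample point, or
* there is a $k$-obstruction of radius less than $2R$ with all vertices in $B(z_i,10R)$.

If no $A_i$ occurs, the sample is $2R$-dense. Every obstruction would then have radius less than $2R$ and lie in some $B(z_i,10R)$, so there is none.

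The event $A_i$ depends only on the sample in $B(z_i,14R)$. It is therefore independent of the family of all but at most $\Delta$ of the other events, where $\Delta$ does not depend on $n$. By Lemma 8,
$$\mathbb P(A_i)\le e^{-c(\log n)^d}+Cn^{1-4k/d}R^d\le q_n:=C'n^{1-4k/d}R^d.$$
Here $q_n=C'n^{-4k/d}(\log n)^d\to0$.

The Lovász local lemma [2] says that if $\mathbb P(A_i)\le y(1-y)^\Delta$ for all $i$, then no $A_i$ occurs with probability at least $(1-y)^N$. For large $n$ we may take $y=2q_n$. Hence
$$\pi_k(n)\ge(1-2q_n)^N\ge\exp(-Cn^{1-4k/d}).\qquad∎$$

## 6. Curvature creates defects

Put $m_1=d+3$ and $m_2=d+2$.

**Proposition 9.** *Suppose $(M,D)$ is not exceptional. There are a nonempty open set $O\subset M$ and $\varepsilon_0>0$ with the following property. For $o\in O$, $0<\varepsilon<\varepsilon_0$ and $k=1,2$, there is an open set*
$$G_k(o,\varepsilon)\subset B(o,3\varepsilon)^{m_k},\qquad\operatorname{vol}G_k(o,\varepsilon)\ge c\,\varepsilon^{dm_k+4k},$$
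*such that:*

*(i) For $S\in G_1$, some $(d-1)$-simplex lies in three $d$-simplices of $\operatorname{Del}(S)$. Each of these has an empty circumscribed ball contained in $B(o,3\varepsilon)$.*

*(ii) For $S\in G_2$, every $(d+1)$-point subset of $S$ has an empty circumscribed ball whose closure lies in $B(o,1.03\varepsilon)$. The points of $S$ are more than $1.05\varepsilon$ apart.*

*Proof.* **Step 1: points on a $(d-2)$-sphere.** Choose $o_0$ and a unit vector $e$ such that $J(u)=J_{o_0}(e,u)$ is nonconstant on the unit sphere $\mathbb S$ of $e^\perp$. Fix a smooth frame near $o_0$. There are $u_1,\dots,u_{d+2}\in\mathbb S$ such that

* (A) any $d$ of them are affinely independent;
* (B) $J$ does not agree with an affine function on any $d+1$ of them;
* (C) their mutual distances exceed $1.1$.

Indeed, $J$ is even and nonconstant, so $1$, $J$ and the $d-1$ coordinate functions are linearly independent on $\mathbb S$. Conditions (A) and (B) thus ask that finitely many nonzero analytic determinants do not vanish. As $\mathbb S$ is connected, they hold on a dense open set. Condition (C) is open. It holds for a regular pentagon if $d=3$, and for $d+2$ vertices of a cross-polytope if $d\ge4$.

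For $k=1,2$, write $u_{d+k}=\sum_{i\le d}a_{ki}u_i$ with $\sum_ia_{ki}=1$. Define $\ell:\mathbb R^{d+2}\to\mathbb R^2$ by
$$\ell_k(w)=w_{d+k}-\sum_{i\le d}a_{ki}w_i.$$
Its kernel consists of the vectors $(f(u_i))_i$ with $f$ affine. Let $\mathbf e_j$ be the standard basis vectors of $\mathbb R^{d+2}$ and $\mathbf 1$ their sum. Put
$$g_j=\ell(\mathbf e_j),\qquad\kappa=\ell\big((J(u_i))_i\big).$$
By (A), $g_j\ne0$. By (B), $\kappa\notin\mathbb Rg_j$ for every $j$, and $\kappa_1\ne0$. The affine dependence among $u_1,\dots,u_{d+1}$ has coefficients of both signs. After relabelling these points, we may therefore assume $\kappa_1>0$.

**Step 2: a family of configurations.** Work in the chart $v\mapsto\varphi_o(\varepsilon v)$, with $o$ near $o_0$. Choose $v_1,\dots,v_d\in\mathbb R^d$ freely near $u_1,\dots,u_d$. They determine a $(d-2)$-sphere $\Sigma$, with centre $\bar v$ near $0$ and radius $r_\Sigma$ near $1$. Its hyperplane has a unit normal $\nu$ near $e$. Choose $v_{d+1},v_{d+2}\in\Sigma$ near $u_{d+1},u_{d+2}$, and put
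$$p_i=v_i+\varepsilon^2\big(\alpha_i(v_i-\bar v)+\beta_i\nu\big),$$
where $\alpha_i=\beta_i=0$ for $i\le d$ and the other four coefficients are free.

Write $\theta=(o,v,\alpha,\beta)$. A *base parameter* $\theta_0$ is one with $o=o_0$ and $v_i=u_i$ for all $i$.

We look for circumcentres of the form
$$x(t,y)=\bar v+t\nu+\varepsilon^2y,\qquad t\in[-1,1],\quad y\in e^\perp.$$
Since $|\bar v+t\nu-v_i|^2=t^2+r_\Sigma^2$, equation (1) shows that
$$w_i(t,y)=\varepsilon^{-2}\Big(H_{o,\varepsilon}(x(t,y),p_i)-\tfrac12(t^2+r_\Sigma^2)\Big)$$
extends smoothly to $\varepsilon=0$, jointly in all variables. Comparing the $w_i$ is the same as comparing the distances from $x(t,y)$ to the $p_i$. At $(\theta,\varepsilon)=(\theta_0,0)$, equation (2) gives
$$w_i=Q_{o_0}(te,0)-\langle y,u_i\rangle+\alpha_i-\beta_it+Q_{o_0}(0,u_i)+t^2J(u_i).\tag{4}$$
Consequently
$$\ell(w)=F(t):=\kappa t^2+\kappa't+\kappa'',$$
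where $\kappa',\kappa''\in\mathbb R^2$ can be prescribed arbitrarily by choosing $\alpha,\beta$ in $\theta_0$. For fixed $t$, the map $y\mapsto w$ is an affine bijection from $e^\perp$ to $\ell^{-1}(F(t))/\mathbb R\mathbf 1$.

**Step 3: proof of (i).** Discard $p_{d+2}$ and add two points $z_\pm$, chosen freely near $\pm2e$. Choose $\theta_0$ so that $F_1(t)=\kappa_1(t^2-\frac14)$.

At $(\theta_0,0)$, the equations $w_1=\dots=w_d$ form a nonsingular linear system for $y$. For nearby $(\theta,\varepsilon)$, the implicit function theorem gives a continuous, uniformly bounded solution $y(t)$ on $[-1,1]$. Along this curve, the three functions
$$w_{d+1}-w_1,\qquad H_{o,\varepsilon}(x,z_+)-H_{o,\varepsilon}(x,p_1),\qquad H_{o,\varepsilon}(x,z_-)-H_{o,\varepsilon}(x,p_1)$$
are uniformly close to
$$\kappa_1(t^2-\tfrac14),\qquad\tfrac32-2t,\qquad\tfrac32+2t.$$
They therefore have zeros near $\frac12$, $\frac34$ and $-\frac34$ respectively. At each of these zeros, the other two functions are positive.

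So $\{p_1,\dots,p_d\}$ forms a Delaunay simplex with each of $p_{d+1}$, $z_+$ and $z_-$. The three balls have centres within $0.8\varepsilon$ of $o$ and radii below $1.3\varepsilon$.

**Step 4: proof of (ii).** Let $\kappa^\perp$ be $\kappa$ rotated by a right angle. For small $\gamma>0$, choose $\theta_0$ so that
$$F(t)=(t^2-\gamma^2)\kappa+\gamma t\,\kappa^\perp.$$
The map $u\mapsto u-1/u$ is a diffeomorphism from each of $(0,\infty)$ and $(-\infty,0)$ onto $\mathbb R$. Hence this parabola crosses transversally every open ray from the origin that is not parallel to $\kappa$. In particular, it crosses the ray through $g_j$ at a time $t_j$ proportional to $\gamma$. Fix $\gamma$ so that all $|t_j|<0.01$.

By Step 2, there is $y_j$ with
$$w(t_j,y_j)\in\mathbb R\mathbf 1+\xi_j\mathbf e_j,\qquad\xi_j>0.$$
That is, the $w_i$ with $i\ne j$ are equal, and $w_j$ is larger.

These $d$ equations in the $d$ unknowns $(t,y)$ have nonsingular Jacobian. Indeed, suppose a variation $(\dot t,\dot y)$ has $\dot w\in\operatorname{span}(\mathbf 1,\mathbf e_j)$. Applying $\ell$ gives $F'(t_j)\dot t\in\mathbb Rg_j$, so $\dot t=0$ by transversality. By (4), $\langle\dot y,u_i\rangle$ is then constant for $i\ne j$, and (A) gives $\dot y=0$.

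All $d+2$ solutions therefore persist for $(\theta,\varepsilon)$ near $(\theta_0,0)$. They give the required empty balls. In rescaled units, their centres are close to $t_je$ and their radii are close to $(1+t_j^2)^{1/2}$. So their closures lie in $B(o,1.03\varepsilon)$. The separation follows from (C).

**Step 5: volume.** In Steps 3 and 4, the allowed neighbourhood of $\theta_0$ does not depend on $\varepsilon$. Thus $p_1,\dots,p_d$ and $z_\pm$ range over fixed open sets in the rescaled chart.

Given $p_1,\dots,p_d$, the parameters $(v_i,\alpha_i,\beta_i)$ for $i>d$ give cylindrical coordinates for $p_i$ about the axis $\bar v+\mathbb R\nu$. The radial coordinate is $r_\Sigma(1+\varepsilon^2\alpha_i)$ and the height is $\varepsilon^2\beta_i$. So each of the $k$ points $p_i$ with $i>d$ ranges over an open set of volume at least $c\varepsilon^4$. Scaling back multiplies the total volume by at least $c\varepsilon^{dm_k}$. ∎

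The next lemma shows that the defect in (ii) cannot be cancelled elsewhere in the complex.

**Lemma 10.** *Let $P$ be $r_0$-dense, with $\dim\operatorname{Del}(P)\le d$. Suppose $S\subset P$ consists of $d+2$ points in a ball of radius $r_0$, and all its $(d+1)$-point subsets belong to $\operatorname{Del}(P)$. Then $\dim H_d(\operatorname{Del}(P);\mathbb F_2)\ge2$. In particular, $\operatorname{Del}(P)$ is not homotopy equivalent to $M$.*

*Proof.* By compactness, the Voronoi cells have open neighbourhoods $N_p\subset B(p,r_0)$ whose nerve is still $\operatorname{Del}(P)$. A subordinate partition of unity factors the nerve equivalence $M\to\check C(P)$ through $\operatorname{Del}(P)$. Hence
$$H_d(\operatorname{Del}(P);\mathbb F_2)\to H_d(\check C(P);\mathbb F_2)\cong\mathbb F_2$$
is onto. The cycle $\partial S$ is nonzero in the first group, because there are no $(d+1)$-simplices. It lies in the kernel, because $S\in\check C(P)$. ∎

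## 7. Proofs of Theorem 1(b) and Theorem 2

**Proof of Theorem 1(b).** Put $\varepsilon=n^{-1/d}$. Choose at least $cn$ disjoint balls $B(o,3\varepsilon)$ with $o\in O$. Call such a ball *defective* if it contains exactly $m_k$ sample points and, in some order, they form a tuple in $G_k(o,\varepsilon)$. The simplices given by Proposition 9 then belong to the Delaunay complex of the whole sample.

In the Poisson model, the balls are defective independently. A ball $B$ is defective with probability at least
$$e^{-n\mu(B)}\frac{n^{m_k}}{m_k!}\,\mu^{\otimes m_k}(G_k)\ge c\varepsilon^{4k}.$$
So the probability that no ball is defective is at most $\exp(-cn^{1-4k/d})$.

For $n$ independent points, let $Z$ count the balls containing exactly $m_k$ points. Then $\mathbb EZ\ge cn$, and moving one point changes $Z$ by at most $2$. By the bounded differences inequality, $Z\ge\mathbb EZ/2$ except with probability $e^{-cn}$. Given all the counts, these $Z$ balls are defective independently, each with probability at least $c\varepsilon^{4k}$. We obtain the same bound, up to an additive $e^{-cn}$.

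For $k=1$, a defective ball rules out a homeomorphism. Indeed, in a simplicial complex homeomorphic to $M$, every $(d-1)$-simplex lies in exactly two $d$-simplices.

For $k=2$, a defective ball rules out a homotopy equivalence by Lemma 10, provided the sample is generic and $r_0$-dense.

In all cases, $\pi_k(n)\le\exp(-cn^{1-4k/d})+Ce^{-cn}$. For large $n$, the last term is absorbed by decreasing $c$ in the first. ∎

**Proof of Theorem 2.** Suppose $(M,D)$ is not exceptional. Take $S\in G_2(o,\delta)$ with $\delta$ small. Put $B=B(o,1.03\delta)$ and $\varepsilon'=1.05\delta$.

Add points of $\partial B$ to $S$ for as long as the set remains $\varepsilon'$-separated. Every $y\in\partial B$ then lies in $B(p,\varepsilon')$ for some chosen point $p$. This convex ball also contains $o$, so it contains the geodesic from $o$ to $y$. Hence the balls $B(p,\varepsilon')$ cover $\overline B$.

Now extend to a maximal $\varepsilon'$-separated set $P\subset M$. It is an $\varepsilon'$-net with $P\cap B=S$, so all $(d+1)$-point subsets of $S$ are Delaunay. This persists under small perturbations, because $G_2$ is open and the circumscribed balls of Step 4 vary continuously and have closures inside $B$.

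By compactness, $P$ is $\varepsilon$-dense for some $\varepsilon<\varepsilon'$. By Lemma 4, a small perturbation makes it a generic $\varepsilon$-net. Its Delaunay complex has dimension at most $d$ by (G1), and by compactness this too persists under small perturbations. Lemma 10 gives the first assertion, and hence $3\Rightarrow1$.

The implication $2\Rightarrow3$ is trivial. The implication $1\Rightarrow2$ is folklore (see [8]), and we recall the proof. In constant curvature, bisectors are hyperplanes in the local projective model. The Voronoi faces of a sufficiently dense generic set are therefore convex polytopes, of the dimensions found in Section 2. The last paragraph of the proof of Proposition 5 then applies. On a round sphere, chordal and geodesic distances have the same Voronoi faces, so this also covers the hypersurface case. ∎

## References

1. N. Amenta, M. Bern. Surface reconstruction by Voronoi filtering. *Discrete Comput. Geom.* 22 (1999).
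2. N. Alon, J. Spencer. *The Probabilistic Method*. Wiley. Chapter 5.
3. U. Bauer, H. Edelsbrunner. The Morse theory of Čech and Delaunay complexes. *Trans. Amer. Math. Soc.* 369 (2017).
4. A. Björner. Posets, regular CW complexes and Bruhat order. *European J. Combin.* 5 (1984).
5. I. Benjamini, O. Schramm. Conformal invariance of Voronoi percolation. *Comm. Math. Phys.* 197 (1998).
6. O. Bobrowski, G. Oliveira. Random Čech complexes on Riemannian manifolds. *Random Structures Algorithms* 54 (2019).
7. J.-D. Boissonnat, R. Dyer, A. Ghosh. Delaunay triangulation of manifolds. *Found. Comput. Math.* 18 (2018).
8. J.-D. Boissonnat, R. Dyer, A. Ghosh, N. Martynchuk. An obstruction to Delaunay triangulations in Riemannian manifolds. *Discrete Comput. Geom.* 59 (2018).
9. D. Bulavka, E. Nevo, Y. Peled. The typical algebraic shifting of a surface. arXiv:2509.26525.
10. P. Calka, A. Chapron, N. Enriquez. Mean asymptotics for a Poisson–Voronoi cell on a Riemannian manifold. arXiv:1807.09043.
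11. S.-W. Cheng, T. K. Dey, E. A. Ramos. Manifold reconstruction from point samples. *Proc. SODA* (2005).
12. R. Dyer, H. Zhang, T. Möller. Surface sampling and the intrinsic Voronoi diagram. *Comput. Graph. Forum* 27 (2008).
13. H. Edelsbrunner, N. R. Shah. Triangulating topological spaces. *Internat. J. Comput. Geom. Appl.* 7 (1997).
14. A. Hatcher. *Algebraic Topology*. Cambridge University Press, 2002.
15. M. Khoury. Improved sampling bounds for restricted Delaunay triangulations via sphere sections. arXiv:2612.03191.
16. G. Leibon. *Random Delaunay triangulations, the Thurston–Andreev theorem, and metric uniformization*. PhD thesis, UC San Diego, 1999.
17. G. Leibon, D. Letscher. Delaunay triangulations and Voronoi diagrams for Riemannian manifolds. *Proc. SoCG* (2000).
18. S. Y. Oudot. On the topology of the restricted Delaunay triangulation and witness complex in higher dimensions. arXiv:0803.1296.
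19. J. R. Shewchuk. Better sampling bounds for restricted Delaunay triangulations and a star-shaped property for restricted Voronoi cells. *Proc. SoCG* (2026); arXiv:2603.19826.
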